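# Optimal dimension of singular sets for polyconvex, quasiconvex and convex minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct minimizers of smooth autonomous integrals $\int F(\nabla u)\,dx$ whose singular sets are as large as partial regularity theory permits. For strongly polyconvex $F$ with bounded Hessian, the singular set of a Lipschitz minimizer can have any Hausdorff dimension in $(0,n)$. For strongly quasiconvex $F$ of quadratic growth, it can have dimension $n$. For uniformly convex $F$ with bounded Hessian, its dimension can be arbitrarily close to $n-2$.

## 1. Introduction

Let $F:\mathbb R^{N\times n}\to\mathbb R$ be smooth. A *minimizer* is a map $u\in W^{1,2}(\Omega;\mathbb R^N)$ minimizing $\int_\Omega F(\nabla v)\,dx$ over $v\in u+W^{1,2}_0$. Its singular set $\operatorname{Sing}u$ is the complement in $\Omega$ of the largest open set on which $u$ is $C^1$. We call $F$ *strongly polyconvex* (respectively *strongly quasiconvex*) if $F-\varepsilon|\cdot|^2$ is polyconvex (respectively quasiconvex) for some $\varepsilon>0$. The first property implies the second. Dimension always means Hausdorff dimension.

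### Known results

For strongly quasiconvex integrands, $\operatorname{Sing}u$ has measure zero. This is due to Evans [E], and to Acerbi and Fusco [AF2] without a growth condition on $D^2F$. Bärlin, Gmeineder, Irving and Kristensen [BGIK] gave a direct proof.

Kristensen and Mingione [KM] proved $\dim\operatorname{Sing}u\le n-\delta$ for Lipschitz minimizers. In [BGIK] this is extended to gradients in BMO, under a uniform condition on $D^2F$. De Filippis, Kristensen, Mingione and Strong [DKMS] recently proved it for all minimizers, together with fractional differentiability of $\nabla u$, assuming the natural upper bound on $D^2F$. In all these results $\delta>0$ depends on the integrand.

In the other direction, Guerra and Tione [GT] constructed a strongly polyconvex planar example with one singular point. This gives singular sets of dimension $n-2$. As they explain, it is a long-standing problem to improve the bound $n-\delta$ or to show that it cannot be improved.

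For uniformly convex $F$ with bounded Hessian, the classical bound is $n-2-\delta$; see [G] and the introduction of [GT]. The examples of Nečas [N], Šverák and Yan [SY1, SY2], and Mooney and Savin [MS] give dimension at most $n-3$.

Larger singular sets were known for non-minimizing critical points [MŠ] and for nonautonomous integrands with nonstandard growth [FMM].

### New results

We close both gaps.

**Theorem A.** *Let $n\ge2$. There is $N=N(n)$ with the following property. For every $s\in(0,n)$ there are a smooth strongly polyconvex $F:\mathbb R^{N\times n}\to[0,\infty)$ with bounded Hessian and a Lipschitz map $u:(-1,1)^n\to\mathbb R^N$ such that:*

1. *$F^{-1}(0)$ is compact, $F(\nabla u)=0$ a.e., and $u$ is the unique minimizer for its boundary values;*
2. *$\operatorname{Sing}u$ is a compact Cantor set of dimension $s$, and $u$ is smooth elsewhere;*
3. *$\nabla u\notin W^{\sigma,p}_{\rm loc}$ whenever $0<\sigma<1\le p<\infty$ and $\sigma p\ge n-s$.*

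Thus the dimension gap in [KM, BGIK, DKMS] and the differentiability exponent in [DKMS] admit no positive lower bounds depending only on $n$ and $N$.

**Theorem B.** *Let $n\ge2$. There are $N$, a smooth strongly quasiconvex $F:\mathbb R^{N\times n}\to\mathbb R$ with*
$$c|Z|^2-C\le F(Z)\le C(1+|Z|^2),$$
*and a minimizer $u$ on the unit ball with $\dim\operatorname{Sing}u=n$. If $n\ge3$, the singular set can be taken compact.*

Thus no dimension reduction holds under the hypotheses of [AF2] or [BGIK, Theorem 3.1]. The bound on $D^2F$ cannot be dropped from [DKMS].

**Theorem C.** *Let $n\ge3$ and $s\in(0,1)$. There are $N$, a smooth $F:\mathbb R^{N\times n}\to\mathbb R$ with $c\,\mathrm{Id}\le D^2F\le C\,\mathrm{Id}$, and a Lipschitz minimizer $u$ on the unit ball with*
$$\dim\operatorname{Sing}u=n-3+s.$$

In Theorem C, $N$ depends on $s$. We have not optimized the target dimensions, and we make no claim for small $N$.

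### Method

We first construct the map and then fit an integrand to the closure $K$ of the range of its gradient. This use of null Lagrangians comes from [SY1] in the convex case and from [GT] in the polyconvex case. In those papers $K$ is an orbit of a compact group.

Here $K$ is locally parametrized by a position in a cell of a Cantor construction and a *label* recording the address of that cell. Labels of neighbouring cells are affine functions of each other. This keeps $K$ locally inside a smooth manifold, which allows $F$ to be smooth. The required positivity of minors comes from solving divergence inequalities on the complement of the Cantor set.

**Notation.** Let $\mathcal N$ be the span of the $2\times2$ minors on the matrix space in question. For $q\in\mathcal N$, we write $q(\cdot,\cdot)$ for the associated symmetric bilinear form. Recall that $\int q(\nabla u,\nabla\varphi)=0$ for $u\in W^{1,2}$ and $\varphi\in W^{1,2}_0$. *Polyaffine* means affine plus an element of $\mathcal N$. Positive constants $c,C$ may change from line to line.

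## 2. From sets of matrices to integrands

Let $K\subset\mathbb R^{N\times n}$ be compact. We say that $q\in\mathcal N$ *exposes $K$ at $A\in K$* if:

* **(E1)** $q(B-A)>0$ for all $B\in K\setminus\{A\}$;
* **(E2)** a neighbourhood of $A$ in $K$ lies in a smooth embedded submanifold $\mathcal M$, and $q$ is positive definite on $T_A\mathcal M$.

The following lemma adapts the extension arguments of [SY1, GT] to sets that are not manifolds.

**Lemma 2.1.**

(a) *Suppose that $K$ is exposed at each of its points. Suppose also that for each $Z\notin K$ some polyaffine function is positive at $Z$ and negative on $K$. Then there is a smooth strongly polyconvex $F\ge0$ with bounded Hessian and $F^{-1}(0)=K$.*

(b) *Suppose that a single $q$ exposes $K$ at every point. Then there is a smooth uniformly convex $F$ with bounded Hessian and $DF=Dq$ on $K$.*

*Proof.* **Step 1: a function vanishing on $K$.** Let $q_A$ expose $K$ at $A$. Multiplying $\operatorname{dist}^2(\cdot,\mathcal M)$ by a cutoff near $A$ gives a smooth $G_A\ge0$ that vanishes on $K$ and has $\ker D^2G_A(A)=T_A\mathcal M$. After replacing $q_A$ by a small positive multiple, $G_A+q_A$ is uniformly convex on a ball $B(A,\rho)$.

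Both $G_A$ and $DG_A$ vanish on $K$. Hence $q_A(B-A')>0$ for distinct $A',B\in K\cap B(A,\rho)$. By (E1) and continuity, the same holds for $B\in K\setminus B(A,\rho)$ when $A'$ is close to $A$. So $(G_A,q_A)$ serves all points of $K$ near $A$.

Take a finite cover of $K$ by such neighbourhoods. Let $G$ be the sum of the corresponding $G_A$ and of a smooth nonnegative function with zero set $K$. Then $G^{-1}(0)=K$, and each $A\in K$ has a form $q$ satisfying (E1) and $D^2(G+q)(A)>0$. In case (b), the smallest of the finitely many multiples of $q$ works everywhere, because $D^2G\ge0$ on $K$. It suffices to prove (b) for that multiple.

**Step 2: extension.** For such $A$ and $q$, consider the Taylor remainder of $G+q$,
$$R_q(Y,Z)=G(Y)-G(Z)-DG(Z)(Y-Z)+q(Y-Z).$$
It is at least $c|Y-Z|^2$ for $Y,Z$ in a ball around $A$. It is positive when $Z=A$ and $Y\in K$ lies outside that ball. Continuity and compactness therefore give a bounded open $U\supset K$, a number $\varepsilon>0$, and forms $q_Z$ from a finite list such that
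$$R_{q_Z}(Y,Z)\ge\varepsilon|Y-Z|^2\qquad(Y,Z\in U).$$
Consequently
$$H_0(Y)=\sup_{Z\in U}\big[G(Z)+DG(Z)(Y-Z)-q_Z(Y-Z)+\varepsilon|Y-Z|^2\big]$$
is strongly polyconvex, grows at most quadratically, and equals $G$ on $U$. Fix $R$ with $\overline U\subset B_R$.

In case (a), choose finitely many polyaffine $P_j$, negative on $K$, with $\max_jP_j>0$ on $\overline B_R\setminus U$. For small $\varepsilon'$ and large $\Lambda$, put
$$H=\max\big\{H_0,\ \max_jP_j+\varepsilon'|\cdot|^2,\ \Lambda(|\cdot|^2-R^2)\big\}.$$
This function is strongly polyconvex, positive off $K$, and equal to $G$ near $K$.

In case (b), $H_0+q$ is uniformly convex. For large $\Lambda$, the function $H=\max\{H_0+q,\Lambda(|\cdot|^2-R^2)\}$ is uniformly convex and equals $G+q$ near $K$.

In both cases $H=\Lambda(|\cdot|^2-R^2)$ outside a compact set.

**Step 3: smoothing.** Let $H_\delta$ be a standard mollification of $H$. Mollification preserves strong polyconvexity and uniform convexity, with their constants. Let $0\le\chi\le1$ be a cutoff that equals $1$ near $K$ and is supported where $H$ is smooth. Put
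$$F=H_\delta+\chi(H-H_\delta).$$
The last term tends to zero in $C^2$ as $\delta\to0$. So $F$ has the required properties for small $\delta$. ∎

## 3. Cantor sets

Let $0<\lambda<1/2$ and $S_ix=\lambda x+b_i$ for $i=0,\dots,m-1$. We use two configurations.

* **(I)** $O=(-1,1)^n$, $m=2^n$, and the $b_i$ are the points $(\pm\frac12,\dots,\pm\frac12)$.
* **(II)** $O=B_1\subset\mathbb R^3$, $m=2$, and the $b_i$ are the points $(\pm\frac12,0,0)$.

The sets $\overline{S_iO}$ are disjoint subsets of $O$. The attractor $E$ is a null set of dimension $s=\log m/\log(1/\lambda)$. This takes every value in $(0,n)$ in (I), and every value in $(0,1)$ in (II). Put $d=\operatorname{dist}(\cdot,E)$.

For finite words $I$, define $S_\emptyset=\mathrm{id}$, $S_{Ii}=S_I\circ S_i$ and $r_I=\lambda^{|I|}$. Let $\mathsf N(I)$ consist of $I$, its parent and its children.

Choose concentric dilates $O^-\Subset O\Subset O^+$ such that the $\overline{S_iO^+}$ are disjoint subsets of $O^-$. Put
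$$\Delta=\overline O\setminus\bigcup_iS_iO,\qquad V=O^+\setminus\bigcup_i\overline{S_iO^-},\qquad V_I=S_IV .$$
Then $V$ is a connected open neighbourhood of $\Delta$. The following facts are immediate.

* The *cells* $S_I\Delta$ cover $O\setminus E$ and have disjoint interiors.
* The sets $V_I$ avoid $E$, and $V_I$ meets $V_J$ only if $J\in\mathsf N(I)$. Each point lies in at most two of them.
* We have $d\le Cr_I$ on $V_I$, and $d\ge cr_I$ on $S_I\Delta$.

Fix $\chi\in C_c^\infty(O)$ with $\chi=1$ near $\overline{O^-}$ and $\int\chi=0$. Let $\theta=\chi-\sum_i\chi\circ S_i^{-1}$. By telescoping,
$$\theta\in C_c^\infty(V),\qquad\int\theta=0,\qquad\sum_I\theta\circ S_I^{-1}=1\ \text{ on }O^-\setminus E.\tag{3.1}$$

We construct our maps on $\Omega=S_{I_0}O$ for a suitably long word $I_0$. Rescaling turns $(\Omega,E\cap\Omega)$ into $(O,E)$ without changing the values of the gradient.

Finally, a smooth map on $\Omega\setminus E$ with $|u|\le Cd$ and $|\nabla u|\le C$ extends by zero to a Lipschitz map. Indeed, either the segment $[x,y]$ avoids $E$, or both $d(x)$ and $d(y)$ are at most $|x-y|$.

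## 4. Proof of Theorem A

Use configuration (I), with $|I_0|=3$. Only words with $|I|\ge2$ have $V_I\cap\Omega\neq\emptyset$. For $\varphi\in C_c^\infty(V)$ and a parity $p\in\{0,1\}$, write
$$\langle\varphi\rangle_p=\sum_{|I|\equiv p}\varphi\circ S_I^{-1},\qquad[\varphi]_p=\sum_{|I|\equiv p}r_I\,\varphi\circ S_I^{-1}.$$
The terms of each sum have disjoint supports.

### Step 1: holes

The set $\Delta$ is a union of $3n$ closed boxes. Enclose each in open boxes $R\Subset R'\Subset V$. A *class* is a pair $\beta=(R,p)$. There are $6n$ classes, whatever the value of $\lambda$. Put
$$H_\beta=\bigcup_{|I|\equiv p}S_IR,\qquad H'_\beta=\bigcup_{|I|\equiv p}S_IR'.$$
The sets $H_\beta$ cover $\Omega\setminus E$.

For each $R$ there is a smooth map $\Phi_R:R'\to R'$ that is constant near $\overline R$, is the identity outside a compact subset of $R'$, and has $\det\nabla\Phi_R\ge0$. To construct it, translate the centre of $R$ to $0$. Let $\rho$ be the gauge of a smooth convex body in $R'$ whose interior contains $\overline R$. Take $\Phi_R(y)=\sigma(\rho(y))y$, where $\sigma$ is smooth and nondecreasing, vanishes near $[0,\max_{\overline R}\rho]$, and equals $1$ on $[1,\infty)$. The Jacobian is $\sigma^{n-1}(\sigma+\rho\sigma')\ge0$.

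Choose a cutoff $\zeta_R$ that equals $1$ on $R$ and is compactly supported in an open set where $\Phi_R$ is constant. Choose $\psi\in C_c^\infty(V)$ equal to $1$ on an open set $V'$ containing $\operatorname{supp}\theta$ and all the $\overline{R'}$.

### Step 2: a nonnegative sum of minors vanishing on the holes

Since $V$ is connected and $\int\theta=0$, we have $\theta=\operatorname{div}a$ for some $a\in C_c^\infty(V;\mathbb R^n)$. By (3.1), the field $X=[a]_0+[a]_1$ satisfies $\operatorname{div}X=1$ on $O^-\setminus E$.

For $\beta=(R,p)$, let $\Phi_\beta$ equal $S_I\Phi_RS_I^{-1}$ on $S_IR'$ for $|I|\equiv p$, and the identity elsewhere. Put
$$X^\beta=\operatorname{adj}(\nabla\Phi_\beta)\,X\circ\Phi_\beta.$$
Piola's identity gives $\operatorname{div}X^\beta=\det\nabla\Phi_\beta$ on $\Omega\setminus E$.

Let $v^\beta$ be the map with the $4n$ components
$$f_{k,i}=\langle\theta\rangle_kX_i^\beta,\qquad g_{k,i}=(1-\langle\zeta_R\rangle_p)\,[\psi\,y_i]_k\qquad(k=0,1;\ i=1,\dots,n).$$
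On the support of $f_{k,i}$ we have $\partial_lg_{k,j}=\delta_{lj}$. Taking the indices $i$ modulo $n$, we obtain
$$q_*(\nabla v^\beta):=\sum_{k,i}\frac{\partial(f_{k,i},g_{k,i+1})}{\partial(x_i,x_{i+1})}=\sum_{k,i}\partial_if_{k,i}=\det\nabla\Phi_\beta .$$
Thus $q_*\in\mathcal N$, and on $\Omega\setminus E$,
$$q_*(\nabla v^\beta)\ge0,\qquad q_*(\nabla v^\beta)=1\text{ off }H'_\beta,\qquad v^\beta=0\text{ on }H_\beta.\tag{4.1}$$

### Step 3: the map

Choose nonnegative $\tau_R\in C_c^\infty(R)$ whose sum is positive on $\Delta$. Dividing the functions $\langle\tau_R\rangle_p$ by their sum gives a partition of unity $(\tau_\beta)$ on $O\setminus E$ subordinate to $(H_\beta)$. Fix a class $\beta_1$ and put $m^\beta=\tau_\beta v^{\beta_1}$. Then
$$\sum_\beta m^\beta=v^{\beta_1},\qquad|\nabla m^\beta|\,|\nabla v^\beta|=0\ \text{ for every }\beta.\tag{4.2}$$

Define labels by $e_\emptyset=0$ and $e_{Ii}=i+2^{-n-1}e_I$. Then $e_{Ii}\in[i,i+\frac12]$. Words that differ within their last two letters have labels at least $2^{-n-2}$ apart. Let $\mathcal C$ be the closure of $\{e_I:|I|\ge2\}$.

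Let $P(y)=(y_iy_j)_{i\le j}$. Its gradient is linear in $y$. Since $\partial(y_i^2,y_iy_j)/\partial(y_i,y_j)=2y_i^2$ for $j\ne i$, there is $q_P\in\mathcal N$ with $q_P(\nabla P(y))=|y|^2$. Define
$$w^p=\sum_{|I|\equiv p}r_I\,\big(\psi P,\ e_I\psi y_1,\ e_I\psi y_2\big)\circ S_I^{-1},\qquad u=\big((v^\beta)_\beta,\ (m^\beta)_\beta,\ w^0,\ w^1,\ P\big).$$
The number of components depends only on $n$.

Let $|I|\ge2$. The functions $r_I^{-1}v^\beta\circ S_I$ and $r_I^{-1}m^\beta\circ S_I$ on $V$ depend only on the parity of $|I|$ and the last two letters of $I$. Given the last letter, the labels of the words in $\mathsf N(I)$ are affine functions of $e_I$. The last two letters are locally constant functions of the label. Hence
$$\nabla u(S_Iy)=\Gamma_p(e_I,y,S_Iy)\qquad(|I|\equiv p,\ y\in V'),$$
where $\Gamma_p(e,y,x)$ is smooth for $e$ near $\mathcal C$, $y\in V'$ and $x\in\mathbb R^n$. Only the last block of $\Gamma_p$ depends on $x$. Its $v^\beta$ blocks are locally independent of $e$.

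In particular, $\nabla u$ is bounded, and all components except $P$ are $O(d)$. So $u$ extends to a Lipschitz map on $\Omega$.

Since $\psi=1$ on $V'$, the parameters $(e,y,x)$ can be read linearly from the $w^p$ block and the last block. Thus the image $\mathcal M_p$ of $\Gamma_p$ is an embedded manifold. The same blocks give a form $q_p\in\mathcal N$ with
$$q_p\big(\Gamma_p(e,y,x)-\Gamma_p(e',y',x')\big)=|e-e'|^2+|y-y'|^2+|x-x'|^2.\tag{4.3}$$

Let $K=\overline{\nabla u(\Omega\setminus E)}$. Write $Z^\beta$ and $\widehat Z^\beta$ for the blocks of a matrix $Z$ corresponding to $v^\beta$ and $m^\beta$. Passing to the closure in (4.1), we get, for $B\in K$ and $\beta=(R,p)$,
$$q_*(B^\beta)\ge0,\qquad\text{and}\qquad q_*(B^\beta)<1\ \Longrightarrow\ B\in\mathcal M_p.\tag{4.4}$$

### Step 4: $K$ is exposed at every point

Each $A\in K$ is a limit of gradients at points of a single $H_\beta$, with $\beta=(R,p)$. So $A=\Gamma_p(e,y,x)$ with $y\in\overline R$. The $v^\beta$ block of $\Gamma_p$ vanishes for $y\in R$. Hence this block vanishes at $A$ and on $T_A\mathcal M_p$. Put
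$$q(Z)=q_p(Z)+\Lambda q_*(Z^\beta).$$
Property (E2) follows from (4.3) and (4.4).

For (E1), let $B\in K\setminus\{A\}$. If $q_*(B^\beta)<1$, then $q(B-A)\ge q_p(B-A)>0$. Otherwise $q(B-A)\ge\Lambda-C$, which is positive for large $\Lambda$.

### Step 5: separation

Suppose that no polyaffine function separates $Z$ from $K$ as in Lemma 2.1(a). By convex separation in the space of entries and $2\times2$ minors, there is a probability measure $\nu$ on $K$ with barycentre $Z$ such that $\int q\,d\nu=q(Z)$ for all $q\in\mathcal N$.

We claim that $q_*(Z^\beta)=0$ for some $\beta$. By (4.2), every minor formed from one row of the $m^\beta$ block and one row of the $v^\beta$ block vanishes on $K$, and hence at $Z$. So if $\widehat Z^\beta\ne0$ for some $\beta$, then $Z^\beta$ has rank at most one. If instead all $\widehat Z^\beta$ vanish, then (4.2) gives $Z^{\beta_1}=0$. The claim holds in both cases.

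By (4.4), $\nu$ is therefore concentrated on some $\mathcal M_p$. But
$$\iint q_p(B-B')\,d\nu(B)\,d\nu(B')=2\int q_p\,d\nu-2q_p(Z)=0.$$
By (4.3), $\nu$ is a Dirac mass. Thus $Z\in K$.

### Step 6: conclusion

Lemma 2.1(a) provides $F\ge0$ with zero set $K$. Since $u$ has zero energy, it is a minimizer.

Any other minimizer $\tilde u$ with the same boundary values has $\nabla\tilde u\in K$ a.e. Let $\varphi\in W^{1,2}_0$ be the last block of $\tilde u-u$. Its gradient lies in the linear space $\nabla P(\mathbb R^n)$, on which $q_P$ is positive definite. Since $\int q_P(\nabla\varphi)=0$, we have $\varphi=0$. For $x\in\Omega\setminus E$, continuity shows that $\nabla u(x)$ is the only element of $K$ with last block $\nabla P(x)$. Hence $\tilde u=u$.

On every cell contained in $\Omega$, (4.3) gives
$$|\nabla u(S_Iy)-\nabla u(S_Iy')|\ge c|y-y'|\qquad(y,y'\in\Delta).$$
Every neighbourhood of a point of $E\cap\Omega$ contains such a cell, so $\operatorname{Sing}u=E\cap\Omega$.

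Finally, let $\sigma$ and $p$ be as in assertion 3. Each cell contributes at least $cr_I^{n-\sigma p}$ to the $p$-th power of the $W^{\sigma,p}$ seminorm of $\nabla u$. The resulting series $\sum_k\lambda^{k(n-\sigma p-s)}$ diverges. ∎

## 5. Proof of Theorem B

We insert small copies of the examples of Theorem A into a minimizer with unbounded gradient. The first step is a truncation of integrands, in the spirit of Zhang [Z].

We use the standard Lipschitz truncation [AF1, Z]. For $\varphi\in C_c^\infty(\mathbb R^n;\mathbb R^N)$ and $t>0$, there is a compactly supported Lipschitz map $\varphi_t$ with
$$|\nabla\varphi_t|\le c_0t,\qquad|\{\varphi_t\ne\varphi\}|\le\frac{c_0}t\int_{\{|\nabla\varphi|>t\}}|\nabla\varphi|,$$
where $c_0=c_0(n,N)\ge1$. In particular, $\int|\nabla\varphi-\nabla\varphi_t|\le C\int_{\{|\nabla\varphi|>t\}}|\nabla\varphi|$.

**Lemma 5.1.** *Let $H$ be smooth and quasiconvex, and let $R>0$. Let $\chi\in C_c^\infty(B_L;[0,1])$ equal $1$ on $B_{(1+2c_0)R}$. Let $g$ be smooth, with $g=0$ on $[0,R/2]$, $g''>0$ on $(R/2,L+2)$, and $g''=0$ on $[L+2,\infty)$. Then $G=\chi H+\Lambda g(|\cdot|)$ is quasiconvex for large $\Lambda$.*

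*Proof.* Write $h_Z(Y)=h(Z+Y)-h(Z)-Dh(Z)Y$, and regard $g$ as a radial convex function on matrices. We must show that $\int G_Z(\nabla\varphi)\ge0$ for all $Z$ and all $\varphi\in C_c^\infty$.

Suppose $|Z|\le R$, and take $t=2R$. Then $\int(\chi H)_Z(\nabla\varphi_t)=\int H_Z(\nabla\varphi_t)\ge0$. Since $\chi H$ is Lipschitz,
$$\int(\chi H)_Z(\nabla\varphi)\ge-C\int_{\{|\nabla\varphi|>2R\}}|\nabla\varphi|.$$
On the other hand, $g_Z(Y)>0$ when $|Y|=2R$. Compactness and convexity give $g_Z(Y)\ge c|Y|$ for $|Y|\ge2R$.

Suppose $R\le|Z|\le L+1$. Then $g_Z(Y)\ge c\min\{|Y|,|Y|^2\}\ge c'|(\chi H)_Z(Y)|$.

Suppose $|Z|>L+1$. Then $(\chi H)_Z(Y)$ is uniformly bounded and vanishes unless $|Z+Y|\le L$. In that event, $g_Z(Y)\ge\int_L^{L+1}(r-L)g''(r)\,dr>0$.

One large $\Lambda$ handles all three cases. ∎

**Lemma 5.2.** *Let $Q=(-1,1)^n$, $s\in(0,n)$, and $N=N(n)$ as in Theorem A. There are a Lipschitz map $v$ compactly supported in $Q$, with $\dim\operatorname{Sing}v=s$, and a function $\mathcal D\in C_c^\infty(Q\times\mathbb R^{N\times n})$ such that:*

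* *$|Z|^2+\mathcal D(x,Z)\ge0$, with equality at $Z=\nabla v(x)$ for a.e. $x$;*
* *$\frac12|Z|^2+\mathcal D(x,Z)$ is quasiconvex in $Z$ for every $x$.*

*Proof.* Take $u$ and $F$ from Theorem A. Multiply $F$ by a constant so that $H=F-|\cdot|^2$ is quasiconvex. Apply Lemma 5.1 with $F^{-1}(0)\subset B_{R/2}$. Then
$$|Z|^2+G(Z)=\chi F+(1-\chi)|Z|^2+\Lambda g(|Z|)$$
is nonnegative and vanishes on $F^{-1}(0)$.

Let $v=\eta u$, where $\eta\in C_c^\infty(Q)$ equals $1$ near $\operatorname{Sing}u$. Take a second cutoff $0\le\eta_1\le1$, equal to $1$ near $\operatorname{Sing}u$ and supported in the interior of $\{\eta=1\}$. Put
$$\mathcal D^0(x,Z)=\eta_1(x)G(Z)+(1-\eta_1(x))\big(|\nabla v(x)|^2-2\nabla v(x):Z\big).$$
This function is smooth, compactly supported in $x$, and quasiconvex in $Z$. It has the first stated property.

For large $|Z|$ we have $|D_Z^j\mathcal D^0|\le C|Z|^{1-j}$ for $j=0,1,2$. Let $\mathcal D=\chi(Z/\rho)\mathcal D^0$ with $\rho$ large. The first property persists. The second holds because $|D_Z^2(\mathcal D-\mathcal D^0)|\le C/\rho$. ∎

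*Proof of Theorem B.* We need a smooth $F_0$ with $2\,\mathrm{Id}\le D^2F_0\le C\,\mathrm{Id}$ and a minimizer $f$ on $B_1$ with unbounded gradient. For $n\ge3$, Šverák and Yan [SY2] proved that
$$f(x)=|x|^{-1-\gamma}\Big(x\otimes x-\tfrac{|x|^2}{n}\mathrm{Id}\Big)$$
minimizes such an integral when $\gamma>0$ is small. For $n=2$, use the Dirichlet integral and $f(z)=\operatorname{Re}\sqrt{1-z}$.

Append to $f$ the harmonic functions $x_ix_j$ with $i<j$, and add their Dirichlet integrand to $F_0$. There is then a linear map $\pi$ with $\pi(\nabla f(x))=x$.

Choose regular points $a_k$ of $f$ such that $A_k=\nabla f(a_k)$ satisfies $|A_{k+1}|>|A_k|+4$. Choose cubes $Q_k=a_k+\rho_kQ\Subset B_1$, with $\rho_k\to0$, on which $f$ is smooth and $|\nabla f-A_k|<1$. These cubes are disjoint.

Let $v_k,\mathcal D_k$ be given by Lemma 5.2 with $s=n-1/k$. Let $0\le\psi\le1$ be a cutoff on matrices, equal to $1$ on $B_1$ and supported in $B_2$. Define
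$$v(x)=\sum_k\varepsilon_k\rho_k\,v_k\Big(\frac{x-a_k}{\rho_k}\Big),\qquad
\mathcal E(Y,Z)=\sum_k\varepsilon_k^2\,\psi(Y-A_k)\,\mathcal D_k\Big(\frac{\pi Y-a_k}{\rho_k},\frac Z{\varepsilon_k}\Big),$$
$$F(Y,Z)=F_0(Y)+|Z|^2+\mathcal E(Y,Z).$$
The terms of $\mathcal E$ have disjoint, locally finite supports, so $F$ is smooth. Choose the $\varepsilon_k>0$ so small that
$$|\nabla v|\le1,\qquad|\mathcal E|\le1,\qquad|D_Y^2\mathcal E|\le\tfrac14,\qquad|D_YD_Z\mathcal E|\le\tfrac14 .$$
Then $F$ has the stated growth, and
$$\mathcal E(Y+\eta,Z+\xi)\ge\mathcal E(Y,Z+\xi)+D_Y\mathcal E(Y,Z)\eta-\tfrac14|\xi||\eta|-\tfrac18|\eta|^2 .$$
For each $Y$, the function $\frac12|\cdot|^2+\mathcal E(Y,\cdot)$ is quasiconvex. Hence, for test maps $\varphi_1,\varphi_2$,
$$\int\big[F(Y+\nabla\varphi_1,Z+\nabla\varphi_2)-F(Y,Z)\big]\ge\int\tfrac34|\nabla\varphi_1|^2+\tfrac38|\nabla\varphi_2|^2 .$$
So $F$ is strongly quasiconvex.

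Finally, $F(Y,Z)\ge F_0(Y)$ everywhere, with equality a.e. along $(\nabla f,\nabla v)$. Thus $u=(f,v)$ is a minimizer. Its singular set is the union of the sets $a_k+\rho_k\operatorname{Sing}v_k$, together with $0$ if $n\ge3$. It has dimension $n$. For $n\ge3$ it is compact, since $a_k\to0$. ∎

## 6. Proof of Theorem C

It suffices to treat $n=3$. For larger $n$, let the map be independent of the extra variables and add the squares of the extra columns to $F$.

Use configuration (II). We need a map $w$ for which a *single* $q\in\mathcal N$ is positive on differences of gradients. We first construct a model for the kernel $q(\nabla w(x),\nabla w(y))$. We then realize it with finitely many components.

### 6.1. A kernel

For a function $\Psi(x,h)$ with values in antisymmetric $3\times3$ matrices, put
$$\mathcal L\Psi=\sum_{i,j}\partial_{x_i}\partial_{h_j}\Psi_{ij}.$$
Write $(X\wedge h)_{ij}=X_ih_j-X_jh_i$. Let $\ell(I,J)$ be the length of the longest common final segment of the words $I$ and $J$.

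**Lemma 6.1.** *There is a smooth $\Psi$ on $(O^+\setminus E)\times\mathbb R^3$, odd in $h$ and zero for $|h|\ge Cd(x)$, such that*
$$\mathcal L\Psi(x,0)=1,\qquad1-\mathcal L\Psi(x,h)\ge c\min\{1,|h|^2/d(x)^2\}.$$
*Moreover, the rescalings $\Psi_I(z,h)=r_I^{-2}\Psi(S_Iz,r_Ih)$ satisfy $\Psi_I-\Psi_J\to0$ in $C^\infty_{\rm loc}(V\times\mathbb R^3)$, uniformly as $\ell(I,J)\to\infty$.*

*Proof.* Let $\mu$ be the natural probability measure on $E$. It satisfies $\mu(B(p,r))\simeq r^s$ for $p\in E$ and $r\le1$. Summing over dyadic annuli gives
$$\int|x-p|^{-s-\gamma}\,d\mu(p)\simeq d(x)^{-\gamma}\qquad(\gamma>0,\ x\in O^+\setminus E).\tag{6.1}$$
Put
$$\delta(x)=\Big(\int|x-p|^{-s-10}d\mu(p)\Big)^{-1/10},\qquad t=\frac{|h|}{\delta(x)}.$$
Then $\delta\simeq d$ and $|\nabla\delta|/\delta\le1.1/d$.

**Step 1: homogeneous solutions.** For each $a\in[0,2]$ we construct $\omega_a$, smooth for $h\ne0$, odd and one-homogeneous in $h$, such that
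$$|\partial_x^\alpha\partial_h^\beta\omega_a|\le C_{a,\alpha,\beta}\,d^{1-|\alpha|}|h|^{1-|\beta|},\qquad\mathcal L(t^a\omega_a)\ge c_at^a.\tag{6.2}$$

*The case $0\le a\le1$.* Let $x'=(0,x_2,x_3)$, so that $|x'|\le d(x)$. Take $\omega_a=x'\wedge h$. With $X=\delta^{-a}x'$ and $\hat h=h/|h|$,
$$\begin{aligned}\mathcal L(t^a\omega_a)&=|h|^a\big[(2+a)\operatorname{div}X-a\,\hat h\cdot(\nabla X)\hat h\big]\\&\ge t^a\big[(2+a)(2-1.1a)-a(1+1.1a)\big]\ge0.6\,t^a.\end{aligned}$$
Note that $\mathcal L\omega_0=4$.

*The case $1<a\le2$.* Put $b=s+a$. Then $b<3$; this is where we need $s<1$. Define
$$\eta=\frac{3-b}2,\qquad\xi=\frac{x\cdot h}{|x||h|},\qquad W=1-\xi^2+\eta,\qquad\Phi(x,h)=|x|^{-b}|h|^aW^{a/2}.$$
Euler's identity gives
$$\mathcal L(\Phi\,x\wedge h)=(3-b)(2+a)\Phi-(h\cdot\nabla_x)(x\cdot\nabla_h\Phi).$$
Direct differentiation gives $x\cdot\nabla_h\Phi=a\eta\,\xi\,|x|^{1-b}|h|^{a-1}W^{a/2-1}$, and then
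$$(h\cdot\nabla_x)(x\cdot\nabla_h\Phi)=\frac{a\eta}W\Big[1-\xi^2+(1-b)\xi^2+(2-a)\xi^2\frac{1-\xi^2}W\Big]\Phi .$$
The bracket is at most $(1-\xi^2)+(3-b)$. Since $W\ge\max\{\eta,1-\xi^2\}$, the right side is at most $(a\eta+a(3-b))\Phi$. Therefore
$$\mathcal L(\Phi\,x\wedge h)\ge\big(2(3-b)-a\eta\big)\Phi\ge(3-b)\Phi .$$
Define $\omega_a$ by
$$t^a\omega_a(x,h)=\int\Phi(x-p,h)\,(x-p)\wedge h\,d\mu(p).\tag{6.3}$$
The integrand has degree $-s-(a-1)$ in $x-p$, and $a-1>0$. So (6.1) gives (6.2). Note that $t^2\omega_2$ is a homogeneous cubic polynomial in $h$.

**Step 2: passing slowly from $a=2$ to $a=0$.** Let $\tau=\log t$. For any smooth function $f$,
$$\mathcal L(f(\tau)\omega_a)=f(\tau)A^a_0+f'(\tau)A^a_1+f''(\tau)A^a_2,$$
where the functions $A^a_j(x,h)$ are independent of $f$, and bounded by (6.2). The inequality in (6.2) says that $A^a_0+aA^a_1+a^2A^a_2\ge c_a$. Hence $A^a_0+\alpha A^a_1+\alpha^2A^a_2\ge c_a/2$ for all $\alpha$ in an interval around $a$.

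Choose a finite smooth partition of unity $(\psi_j)$ on $[0,2]$ subordinate to such intervals, with centres $a_j$. Arrange that $0$ lies only in the interval centred at $0$, and likewise for $2$.

Let $\alpha:\mathbb R\to[0,2]$ be smooth, equal to $2$ near $-\infty$ and to $0$ on $[0,\infty)$, with $|\alpha'|+|\alpha''|\le\varepsilon$. Put $\phi(\tau)=\int_0^\tau\alpha$ and
$$\Psi^*=\sum_jf_j(\tau)\,\omega_{a_j},\qquad f_j=e^\phi\,(\psi_j\circ\alpha).$$
Then $f_j'=\alpha f_j+O(\varepsilon e^\phi)$ and $f_j''=\alpha^2f_j+O(\varepsilon e^\phi)$. For small $\varepsilon$ it follows that
$$\mathcal L\Psi^*\ge ce^{\phi(\tau)}\ge c\min\{1,t^2\}.$$
For $t\ge1$ we have $\Psi^*=\omega_0$. For small $t$, the function $\Psi^*$ is a constant multiple of $t^2\omega_2$, so it is smooth across $h=0$. Thus $\Psi=\frac14(\omega_0-\Psi^*)$ has the first stated properties.

**Step 3: rescaling.** The function $\Psi_I$ is given by the same formulas, with $\mu$ replaced by $\mu_I=r_I^{-s}(S_I^{-1})_\#\mu$. These measures equal $\mu$ on $O^+$ and satisfy $\mu_I(B(z,r))\le Cr^s$ for all $z$ and $r$.

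If $\ell(I,J)=\ell$, then $\mu_I=\mu_J$ on $B(0,c\lambda^{-\ell})$. Only finitely many potentials occur in $\Psi$: the one defining $\delta$ and those in (6.3). Each has a kernel of degree $-s-\gamma$ with $\gamma>0$. The contribution from outside that ball is therefore $O(\lambda^{\gamma\ell})$, locally with all derivatives. This proves the last assertion. ∎

### 6.2. Approximation by minors

**Lemma 6.2.** *There are an integer $L$, a vector-valued $\varphi\in C_c^\infty(V)$, and forms $q_I\in\mathcal N$ depending only on the last $L$ letters of $I$ (all of $I$, if it is shorter), with the following property. Put*
$$k_I(z,z')=q_I(\nabla\varphi(z),\nabla\varphi(z')),\qquad k(x,y)=\sum_Ik_I(S_I^{-1}x,S_I^{-1}y),$$
$$\mathcal R(x,y)=k(x,x)+k(y,y)-2k(x,y).$$
*Then, for $x,y\in O^-\setminus E$,*
$$k(x,x)\ge\tfrac12,\qquad\mathcal R(x,y)\ge c\min\{1,|x-y|^2/d(x)^2\}.\tag{6.4}$$

*Proof.* For a small fixed $\sigma>0$, the functions
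$$\Theta_I(z,z')=\sigma\,\theta\Big(\frac{z+z'}2\Big)\,\Psi_I\Big(\frac{z+z'}2,\frac{z'-z}\sigma\Big)$$
are supported in a fixed compact subset of $V\times V$. They are antisymmetric both as matrices and under $z\leftrightarrow z'$. So $k^0_I=\sum_{i,j}\partial_{z_i}\partial_{z'_j}(\Theta_I)_{ij}$ is symmetric in $(z,z')$.

Define $k^0$ and $\mathcal R^0$ from the $k_I^0$ as in the statement. The chain rule, matrix antisymmetry and (3.1) give
$$k^0(x,y)=\mathcal L\Psi\Big(\frac{x+y}2,\frac{y-x}\sigma\Big),$$
where the right side is read as $0$ if the midpoint lies in $E$. By Lemma 6.1, $k^0(x,x)=1$, and $\mathcal R^0$ satisfies the bound in (6.4).

Fix $\varepsilon>0$. Tensor products of test functions span a dense subspace of $C_c^\infty(V\times V)$. Together with the last assertion of Lemma 6.1, this allows us to approximate all the $\Theta_I$ within $\varepsilon$ in $C^4$ by functions with entries
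$$\sum_{a,b}c^{ab}_{ij}(I)\,\varphi^a(z)\varphi^b(z').$$
Here the finite family $\varphi^a\in C_c^\infty(V)$ is independent of $I$, and the coefficients depend only on the last $L$ letters, for some $L$. After antisymmetrizing, the coefficients are antisymmetric in $(i,j)$ and in $(a,b)$. Then $q_I(Z,Z')=\sum c^{ab}_{ij}(I)Z^a_iZ'^b_j$ is the bilinear form of an element of $\mathcal N$, and $\|k_I-k^0_I\|_{C^2}\le C\varepsilon$.

Every symmetric $C^2$ kernel $g$ satisfies
$$|g(z,z)+g(z',z')-2g(z,z')|\le C\|g\|_{C^2}\min\{1,|z-z'|^2\}.$$
At most four words contribute to $\mathcal R-\mathcal R^0$ at $(x,y)$, and each has $r_I\ge c\min\{d(x),d(y)\}$. Since $d$ is Lipschitz, we obtain
$$|\mathcal R-\mathcal R^0|\le C\varepsilon\min\{1,|x-y|^2/d(x)^2\}.$$
Also $|k(x,x)-1|\le C\varepsilon$. Taking $\varepsilon$ small proves (6.4). ∎

Fix these data from now on. In particular, $|k_I|\le C_0$ for all $I$.

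### 6.3. The map

Giving each word its own copy of $\varphi$ would realize the kernel $k$, but would require infinitely many components. We reuse components and distinguish words by slowly contracting labels. The cyclic reuse of coordinates is as in Assouad's embedding theorem [A].

Let $\varepsilon\in(0,\frac14)$ be small, depending only on $C_0$, and put $\vartheta=1-\varepsilon$. Choose $M$ with $\vartheta^M\le\frac14$ and $\Lambda$ with $\frac23\Lambda\vartheta^L>1$. Let $T$ be $\vartheta$ times the cyclic shift on $\mathbb R^M$. Define
$$e_\emptyset=0,\qquad e_{Ii}=Te_I+(i\Lambda,0,\dots,0).$$
Then $|e_{Ii}-e_{Ji}|=\vartheta|e_I-e_J|$. With $\ell=\ell(I,J)$, we also have $|e_I-e_J|\le\Lambda\vartheta^\ell/\varepsilon$, and
$$|e_I-e_J|\ge\tfrac23\Lambda\vartheta^\ell\qquad\text{if }\ell<\min\{|I|,|J|\}.\tag{6.5}$$
For (6.5), note that the last differing letter contributes $\pm\Lambda\vartheta^\ell$ to one coordinate. The other contributions to that coordinate total at most $\Lambda\vartheta^\ell\sum_{j\ge1}4^{-j}$.

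Choose $L'>L$ such that $\ell(I,J)\ge L'$ implies $|e_I-e_J|\le\varepsilon$. From now on all words have length at least $L'$, and $|I_0|=L'+3$.

The *type* of $I$ consists of its last $L'$ letters and its length modulo $3$. Two types are *close* if their lengths agree modulo $3$ and they contain words $I,J$ with $|e_I-e_J|\le1$. By (6.5), close types share their last $L+1$ letters. Put
$$\kappa(I,J)=\begin{cases}1-|e_I-e_J|^2&\text{if the types of $I$ and $J$ are close},\\0&\text{otherwise.}\end{cases}$$
If $|I|\equiv|J|\pmod3$, then
$$\min\{1,|e_I-e_J|^2\}\le1-\kappa(I,J)\le(1+2\varepsilon)^2\min\{1,|e_I-e_J|^2\}.$$
It follows, with absolute constants, that
$$\kappa(I,J)\ge-C\varepsilon,\qquad1-\kappa(Ii,Ji)=(1+O(\varepsilon))\,(1-\kappa(I,J)).\tag{6.6}$$

Let $w$ have one block for each type $\alpha$, namely
$$w^\alpha=\sum_{I\text{ of type }\alpha}r_I\,(1,e_I,|e_I|^2)\otimes(\varphi\circ S_I^{-1}).$$
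By Section 3, $w$ extends to a Lipschitz map on $\Omega$.

The expression $1-|e-e'|^2$ is a symmetric bilinear form in $(1,e,|e|^2)$ and $(1,e',|e'|^2)$. For each ordered pair of close types, tensor this form with their common form $q_I$, and sum over the pairs. The result is a form $q\in\mathcal N$ with
$$q(\nabla w(x),\nabla w(y))=\sum_{I,J}\kappa(I,J)\,k_I(S_I^{-1}x,S_J^{-1}y).\tag{6.7}$$
In particular, $q(\nabla w(x))=k(x,x)$ on $\Omega\setminus E$.

### 6.4. The form $q$ exposes the range

Let $K=\overline{\nabla w(\Omega\setminus E)}$.

**The main inequality.** Let $x,y\in\Omega\setminus E$. If there are no words $I,J$ of close types with $x\in V_I$ and $y\in V_J$, then (6.4) and (6.7) give
$$q(\nabla w(x)-\nabla w(y))\ge1.\tag{6.8}$$

Otherwise, fix such $I,J$. Write $x=S_Iz$, $y=S_Jz'$, $y^*=S_Iz'$ and $\kappa=\kappa(I,J)$. For $P\in\mathsf N(I)$, let $P'$ be the corresponding word in $\mathsf N(J)$. Since $I$ and $J$ share their last $L+1$ letters, we have $k_P=k_{P'}$ and $S_{P'}^{-1}y=S_P^{-1}y^*$. Thus $k(y,y)=k(y^*,y^*)$.

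Any pair of words contributing to (6.7) lies in $\mathsf N(I)\times\mathsf N(J)$, has equal lengths modulo $3$, and has equal last letters. It is therefore of the form $(P,P')$. By (6.6),
$$q(\nabla w(x),\nabla w(y))=\kappa\,k(x,y^*)+O\big(C_0\varepsilon(1-\kappa)\big).$$
Hence, for small $\varepsilon$,
$$\begin{aligned}q(\nabla w(x)-\nabla w(y))&=\kappa\,\mathcal R(x,y^*)+(1-\kappa)\big[k(x,x)+k(y^*,y^*)+O(C_0\varepsilon)\big]\\&\ge\max\{\kappa,0\}\,\mathcal R(x,y^*)+\tfrac12(1-\kappa).\end{aligned}$$
When $\kappa<0$, we used $|\kappa|\le C\varepsilon$ and $|\mathcal R|\le8C_0$.

Now use (6.4) and $d(x)\le Cr_I$, treating $\kappa\ge\frac12$ and $\kappa<\frac12$ separately. We obtain
$$q(\nabla w(x)-\nabla w(y))\ge c\big(|z-z'|^2+|e_I-e_J|^2\big).\tag{6.9}$$

**Property (E1).** Given the last letter of $I$, the labels of the words in $\mathsf N(I)$ are affine functions of $e_I$. Substituting these affine functions into the formula for $\nabla w$ gives
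$$\nabla w(S_Iz)=\Gamma(e_I,z)\qquad(z\in V).$$
Here $\Gamma$ is smooth on $\mathbb R^M\times\mathbb R^3$ and depends only on $|I|$ modulo $3$ and the last $L'+1$ letters of $I$.

In (6.9), either $I$ and $J$ have the same $\Gamma$, or $|e_I-e_J|\ge c$ by (6.5). In both cases the right side controls $|\nabla w(x)-\nabla w(y)|^2$. Together with (6.8), this gives
$$q(B-A)\ge c|B-A|^2\qquad(A,B\in K).$$

**Property (E2).** Let $A\in K$, and write $A=\lim\nabla w(x_j)$ with $x_j=S_{I_j}z_j$ and $z_j\in\Delta$. After passing to a subsequence, the $I_j$ have the same length modulo $3$ and the same last $L'+1$ letters, and $(e_{I_j},z_j)\to(e,z)$. Thus $A=\Gamma(e,z)$ with $z\in\Delta$.

Suppose $\nabla w(y)$ is close to $A$. For large $j$, (6.8) fails for the pair $(x_j,y)$. So (6.9) applies with some words $P,P'$, where $x_j\in V_P$ and $y\in V_{P'}$. We have $I_j\in\mathsf N(P)$; let $J$ be the corresponding word in $\mathsf N(P')$. By (6.9), the point $(e_J,S_J^{-1}y)$ is close to $(e,z)$. In particular $S_J^{-1}y\in V$, and $J$ has the same $\Gamma$ by (6.5).

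It follows that the image under $\Gamma$ of any neighbourhood of $(e,z)$ contains a neighbourhood of $A$ in $K$.

It remains to examine $D\Gamma(e,z)$. Let $I$ be one of the $I_j$. Distinct words in $\mathsf N(I)$ do not have close types. So for every $e'\in\mathbb R^M$ and $z'\in V$, the definition of $q$ gives
$$q\big(\Gamma(e,z)-\Gamma(e',z')\big)=\mathcal R(S_Iz,S_Iz')+2|e-e'|^2\sum_{P\in\mathsf N(I)}\vartheta^{2(|P|-|I|)}k_P(S_P^{-1}S_Iz,S_P^{-1}S_Iz').$$
At $z'=z$ the sum is at least $\frac12-O(C_0\varepsilon)\ge\frac14$. For $z'$ near $z$, the right side is therefore at least $c(|z-z'|^2+|e-e'|^2)$. Hence $D\Gamma(e,z)$ is injective, and $q$ is positive definite on its image. This proves (E2).

### 6.5. Conclusion

Lemma 2.1(b) gives a smooth uniformly convex $F$ with bounded Hessian and $DF(\nabla w)=Dq(\nabla w)$ a.e. Since $q$ is a null Lagrangian, $w$ solves the Euler–Lagrange system of $F$. By convexity it is a minimizer.

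The map $w$ is smooth off $E$. By (6.9) with $I=J$, its gradient oscillates by a fixed positive amount on every cell in $\Omega$. Hence $\operatorname{Sing}w=E\cap\Omega$, which has dimension $s$. ∎
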